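\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{defn}{\begin{Defn}\rm}{\end{Defn}}
\newenvironment{rem}{\begin{Remark}\rm}{\end{Remark}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.}}%
 {\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\sub}{\subseteq}
\newcommand{\ve}{\varepsilon}
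\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\Evol}{Evol}
\DeclareMathOperator{\evol}{evol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{center}
{\Large\bf Continuous homomorphisms between\\[2mm]
infinite-dimensional Lie groups need not be smooth}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We construct a regular Lie group, modelled on a nuclear Fr\'echet space, with a continuous one-parameter subgroup which is nowhere differentiable. This answers a question of Milnor. More precisely, a modulus of continuity forces homomorphisms to be smooth only if it is dominated by a H\"older modulus. We also find two regular Fr\'echet--Lie groups which are isomorphic as topological groups but have non-isomorphic Lie algebras. In the positive direction, every continuous homomorphism from a regular Lie group to a Lie group modelled on a Mackey complete space with a dominating norm is smooth.

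\section*{Introduction}

In 1982, Milnor asked whether every continuous homomorphism between Lie groups modelled on complete locally convex spaces is smooth \cite{MiP}. The question underlies the Automatic Smoothness Problem (FP10) in Neeb's survey \cite{Nee}. The answer is known to be positive if both groups are locally exponential \cite[Thm.\,IV.1.18]{Nee}, if both are regular and have pro-Lie algebras \cite[Prop.\,7.10]{HaN}, if both are countable direct limits of finite-dimensional groups, and for homomorphisms from finite-dimensional groups to diffeomorphism groups (see \cite{GlF} for the last two cases). For general groups, the best result known to us is Gl\"ockner's theorem \cite{Glo}: a homomorphism $f\colon G\to H$ is smooth if it is H\"older continuous at~$1$ and $L(H)$ is Mackey complete. Han and Saluta \cite{HaS} recently gave negative answers to Milnor's questions on regularity and exponential functions. To our knowledge, the question on homomorphisms has remained open.

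We answer it in the negative, and show that H\"older continuity is the exact threshold. Moduli of continuity are defined in {\bf\ref{modulus}}, and $\T:=\R/2\pi\Z$.\\[3mm]
{\bf Main Theorem.} {\em There is a regular Lie group $H$, diffeomorphic to a nuclear Fr\'echet space, such that the following conditions on a modulus of continuity $\omega$ are equivalent:
\begin{itemize}
\item[\rm(a)] $\omega(t)=O(t^\alpha)$ as $t\to0$, for some $\alpha>0$.
\item[\rm(b)] Every homomorphism from a Lie group to a Lie group with Mackey complete modelling space which is $\omega$-continuous at the identity is smooth.
\item[\rm(c)] Every homomorphism $\T\to H$ which is $\omega$-continuous at the identity is differentiable at some point.
\end{itemize}
In particular, there is a continuous, nowhere differentiable homomorphism $\T\to H$.}\\[3mm]
The implication (a)$\Rightarrow$(b) is Gl\"ockner's theorem. Our second result shows that even isomorphisms can fail to be smooth, in a strong sense.\\[3mm]
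{\bf Theorem A.} {\em There are contractible regular Fr\'echet--Lie groups $G_1$ and $G_2$ which are isomorphic as topological groups, while $L(G_1)$ and $L(G_2)$ are not isomorphic as topological Lie algebras.}\\[3mm]
Nevertheless, the H\"older hypothesis can be removed altogether for a large class of groups. Following Vogt (see \cite[\S29]{MaV}), we call a continuous norm $q_0$ on a locally convex space {\em dominating\/} if for each continuous seminorm $p$ there is a continuous seminorm $r$ with $p^2\le q_0\,r$. Such norms exist on Banach spaces, on the tame Fr\'echet spaces of \cite{Ham}, and on the spaces of compactly supported smooth sections of vector bundles over $\sigma$-compact finite-dimensional manifolds.\\[3mm]
{\bf Theorem B.} {\em Let $G$ be a Lie group which is regular or locally exponential, and $H$ be a Lie group modelled on a Mackey complete space. If $L(H)$ has a dominating norm or $H$ is locally exponential, then every continuous homomorphism $G\to H$ is smooth.}\\[3mm]
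{\bf A simple example.} The mechanism is already visible in an abelian group, if one gives up regularity. Let $E$ be the Fr\'echet space of real sequences $x=(x_k)$ with $\sup_k2^{-k/m}|x_k|<\infty$ for all $m\in\N$. Transporting the addition of $\R$ by $\sinh$ yields the group law
\begin{equation}\label{sinh}
x*y=x\sqrt{1+y^2}+y\sqrt{1+x^2}.
\end{equation}
Its derivatives grow at most polynomially. Applied in each coordinate, it therefore makes $E$ a Lie group. Since $\arsinh$ grows logarithmically,
\[
f(x):=\sum_{k=1}^\infty k^{-3}\arsinh(x_k)
\]
defines a continuous homomorphism $(E,*)\to\R$. But for $v:=(k^3)_k\in E$, we have $f(tv)/t\to\infty$ as $t\to0$. Thus the hypothesis on $G$ in Theorem~B is needed even if $H=\R$ (see Proposition~\ref{character} for details).

For the Main Theorem, we replace $(\R,*)$ with a group $\Gamma$ which has a global chart with polynomial bounds and also contains a circle $\zeta\colon\T\to\Gamma$. The lacunary curve $t\mapsto(\zeta(2^kt))_k$ then is a continuous one-parameter group without a derivative. Most of the work goes into the construction of $\Gamma$, which must be infinite-dimensional. It combines two classical ideas: the homotopies with which Cuntz computed the $K$-theory of the Toeplitz algebra and of ${\mathcal O}_2$ (\cite{Cu2}, \cite{Cu3}), and the infinite repetition trick of Eilenberg and Mazur (cf.\ \cite{Maz}).\\[3mm]
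{\bf Organization of the paper.} Section~\ref{secbase} fixes terminology and introduces tempered maps and weighted mapping groups. Section~\ref{seccirc} constructs the groups $\Gamma$. The Main Theorem is proved in Section~\ref{secmain}, and Theorem~A in Section~\ref{seciso}. Section~\ref{secpos} proves Theorem~B, independently of the constructions. The proofs of some auxiliary results are deferred to two appendices.

\section{Definitions and basic tools}\label{secbase}

\begin{center}{\bf Lie groups and moduli of continuity}\end{center}

\begin{numba}
Smoothness is understood in the sense of Keller's $C^\infty_c$-theory over $\R$, as in \cite{Glo}, \cite{GaN} and \cite{Mil}. All seminorms are assumed continuous, and we write $\|x\|_q:=q(x)$. We put $\N:=\{1,2,\ldots\}$ and $I:=[0,1]$. A Lie group $G$ is {\em regular\/} if each $c\in C^\infty(I,L(G))$ is the left logarithmic derivative of a (unique) smooth curve $\eta\colon I\to G$ with $\eta(0)=1$, and $\evol(c):=\eta(1)$ depends smoothly on $c$. Regular groups have a smooth exponential function. A group is {\em locally exponential\/} if it has a smooth exponential function which is a local diffeomorphism at~$0$.
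\end{numba}

\begin{numba}\label{modulus}
A {\em modulus of continuity\/} is a non-decreasing, subadditive function $\omega\colon[0,\infty[\,\to[0,\infty[$ which is positive for $t>0$ and tends to $0$ as $t\to0$. Subadditivity implies
\begin{equation}\label{subadd}
\omega(T)\min\{t/T,1\}\le2\,\omega(t)\qquad\mbox{for all $t\ge0$ and $T>0$.}
\end{equation}
Let $f\colon G\to H$ be a homomorphism of Lie groups. Using charts, we identify identity neighbourhoods with $0$-neighbourhoods in $L(G)$ and $L(H)$. We call $f$ {\em $\omega$-continuous at the identity\/} if $f$ is continuous and, for each seminorm $q$ on $L(H)$, there are $C>0$ and a seminorm $p$ on $L(G)$ such that
\[
\|f(x)\|_q\le C\,\omega(\|x\|_p)\qquad\mbox{whenever $\|x\|_p<1$.}
\]
For $\omega(t)=t^\alpha$ with $\alpha\in\,]0,1]$, this is the H\"older condition of \cite[Def.\,1.7]{Glo}, and we say that $f$ is {\em $\alpha$-H\"older\/} at the identity. The same terminology applies to other maps and points. By (a) below, the choice of charts does not matter.
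\end{numba}

\begin{numba}\label{facts}
We use three results from \cite{Glo} (Lemma~1.9, Lemma~1.6 and Theorem~3.2).
\begin{itemize}
\item[(a)] $C^1$-maps are $1$-H\"older at each point, and H\"older exponents multiply under composition.
\item[(b)] If $\phi$ is $C^2$ near $0$, then for each seminorm $q$ there is a seminorm $p$ such that $\|\phi(x)-\phi(0)-d\phi(0,x)\|_q\le\|x\|_p^2$ whenever $\|x\|_p<1$.
\item[(c)] A homomorphism $G\to H$ of Lie groups which is $\alpha$-H\"older at the identity for some $\alpha\in\,]0,1]$ is smooth, provided $L(H)$ is Mackey complete.
\end{itemize}
\end{numba}

\begin{center}{\bf Tempered maps and weighted mapping groups}\end{center}

\begin{defn}
A map $\phi\colon E\to F$ between Fr\'echet spaces is {\em polynomially bounded\/} if for each seminorm $q$ on $F$ there are a seminorm $p$ on $E$ and $C,N\in\N$ such that $\|\phi(x)\|_q\le C(1+\|x\|_p)^N$ for all $x\in E$. It is {\em tempered\/} if it is smooth and all of $\phi,T\phi,T(T\phi),\ldots$ are polynomially bounded, where $T\phi(x,v):=(\phi(x),d\phi(x,v))$.
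\end{defn}

Continuous polynomials (always understood over $\R$) are tempered. So are tuples, compositions and differentials of tempered maps. A tempered map with values in a closed vector subspace is tempered as a map to that subspace.

\begin{numba}\label{spaces}
For a Fr\'echet space $E$, we consider four spaces $\cF(E)$ of functions $x\colon X\to E$, defined by weights $w_m$ ($m\in\N$):
\[
\begin{array}{c|cccc}
\cF(E)&\Sigma(E)&\Lambda(E)&C^\infty(I,E)&\cM(E)\\ \hline
X&\N&\N&I&\R\\
w_m(s)&s^m&2^{-s/m}&1&(1+|s|)^{-1/m}
\end{array}
\]
If $X=\N$, put $\|x\|_{q,m}:=\sup_sw_m(s)\|x(s)\|_q$. Otherwise we require $x$ to be smooth and put $\|x\|_{q,m}:=\max_{i\le m}\sup_sw_m(s)\|x^{(i)}(s)\|_q$. The Fr\'echet space $\cF(E)$ consists of those $x$ for which all these seminorms are finite. In each case,
\begin{equation}\label{weights}
w_m\le(w_{mN})^j\qquad\mbox{for all $m,N\in\N$ and $j=1,\ldots,N$.}
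\end{equation}
\end{numba}

The principle behind the next lemma is familiar from Colombeau's generalized functions \cite{Col}. The lemma and Proposition~\ref{mapgp} are proved in Appendix~\ref{appa}.

\begin{la}\label{push}
Let $\phi\colon E\to F$ be tempered, with $\phi(0)=0$. In all four cases, $\phi_*(x):=\phi\circ x$ defines a tempered map $\phi_*\colon\cF(E)\to\cF(F)$.
\end{la}

\begin{defn}
A {\em tempered Lie group\/} $\Gamma=(D,*)$ is a Fr\'echet space $D$ with a group structure whose neutral element is $0$ and whose multiplication and inversion are tempered. It has {\em tempered evolution\/} if there is a tempered map $\Evol\colon C^\infty(I,D)\to C^\infty(I,D)$ such that $\eta:=\Evol(c)$ satisfies
\begin{equation}\label{ode}
\eta(0)=0,\qquad\eta'(t)={\textstyle\frac{d}{d\ve}}\big|_{\ve=0}\;\eta(t)*(\ve c(t)).
\end{equation}
\end{defn}

\begin{prop}\label{mapgp}
Let $\Gamma=(D,*)$ be a tempered Lie group. The pointwise operations turn the Fr\'echet spaces $\Lambda(D)$ and $\cM(D)$ into Lie groups $\Lambda(\Gamma)$ and $\cM(\Gamma)$. Both are regular if $\Gamma$ has tempered evolution.
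\end{prop}

\section{Tempered Lie groups containing a circle}\label{seccirc}

In this section, we prove the following result.

\begin{thm}\label{gamma}
There are tempered Lie groups $\Gamma_1$ and $\Gamma_2$ with tempered evolution, each equipped with an injective smooth homomorphism $\zeta\colon\T\to\Gamma_i$, such that:
\begin{itemize}
\item[\rm(a)] The Fr\'echet space underlying $\Gamma_1$ is nuclear.
\item[\rm(b)] $\zeta(\T)$ is central in $\Gamma_2$.
\item[\rm(c)] All continuous homomorphisms $\R\to\Gamma_i$ are smooth.
\end{itemize}
\end{thm}

Each $\Gamma_i$ will be the product of a unitary group and a vector group.

\begin{numba}\label{alg}
Let $B$ be a unital $C^*$-algebra and $J\sub B$ be a closed ideal. Let $\{0\}=V_0\sub V_1\sub\cdots$ be finite-dimensional $*$-invariant subspaces of $B$ with $1\in V_1$ and $V_nV_m\sub V_{n+m}$. For $r\in\N_0$, put
\[
\rho_n(x):=\dist(x,V_n),\qquad\|x\|_r:=\sup_{n\ge0}\,(n+1)^r\rho_n(x).
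\]
Then $\|x\|_0=\|x\|$ and $\|1\|_r=1$. The spaces $A_r:=\{x\in B\colon\|x\|_r<\infty\}$ are Banach spaces, and $A:=\bigcap_rA_r$ is a Fr\'echet space. Let $x_n,y_n\in V_n$ be best approximations to $x,y\in B$. Since $\|x_n\|\le2\|x\|$ and $xy-x_ny_n=(x-x_n)y+x_n(y-y_n)$, we have
$\rho_{2n+1}(xy)\le\rho_{2n}(xy)\le\rho_n(x)\|y\|+2\|x\|\rho_n(y)$. This gives an estimate of the type studied in \cite{BaC}:
\begin{equation}\label{leib}
\|xy\|_r\le2^{r+1}\big(\|x\|_r\|y\|+\|x\|\,\|y\|_r\big).
\end{equation}
In particular, $A_r$ and $A$ are $*$-algebras with continuous operations. We define
\[
K:=\{u\in A\colon u^*u=uu^*=1,\ u-1\in J\},\qquad\fk:=\{a\in A\cap J\colon a^*=-a\}.
\]
A {\em polynomial contraction\/} of $K$ is a continuous polynomial $h\colon A\to C^\infty(I,A)$ such that $h(u)$ is a path in $K$ from $1$ to $u$, for each $u\in K$.
\end{numba}

Appendix~\ref{appb} provides the two examples we need.

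\begin{prop}\label{examples}
There are two choices of $(B,J,(V_n))$ for which $K$ has a polynomial contraction and $A\cap J$ contains a projection $e\ne0$. In the first, $A$ is nuclear. In the second, $e=1$.
\end{prop}

Fix one of these choices, and a polynomial contraction $h$. Let $P:=C^\infty(I,\fk)$. For $a\in P$, the linear equation $\gamma_a'=\gamma_aa$, $\gamma_a(0)=1$ has a unique solution in each $A_r$, and hence in~$A$. Its values are invertible, $(\gamma_a\gamma_a^*)'=0$, and $\gamma_a'(t)\in J$. Thus $\gamma_a$ is a path in $K$. The map $a\mapsto\gamma_a$ is a bijection from $P$ onto the set of smooth paths in $K$ starting at~$1$. Its inverse is given by the continuous polynomial $\delta(\eta):=\eta^*\eta'$ on $C^\infty(I,A)$.

\begin{la}\label{odetemp}
The map $\gamma\colon P\to C^\infty(I,A)$, $a\mapsto\gamma_a$ is tempered.
\end{la}
\begin{proof}
Solutions of linear differential equations in Banach spaces depend smoothly on the coefficients. Hence $\gamma$ is smooth as a map to each $C^j(I,A_r)$, and thus smooth. Variation of constants gives
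\[
d\gamma(a,b)(t)=\Big(\int_0^t\gamma_a(s)\,b(s)\,\gamma_a(s)^*\,ds\Big)\gamma_a(t),
\]
which is a continuous polynomial in $(\gamma_a,b)$. By induction, each iterated tangent map of $\gamma$ is a continuous polynomial in $\gamma_a$ and the remaining arguments. It therefore suffices to show that $\gamma$ is polynomially bounded.

Fix $r$, and put $c:=2^{r+2}$ and $M:=\sup_t\|a(t)\|_r$. By (\ref{leib}), we have $\|xy\|_r\le c\|x\|_r\|y\|_r$ in general, and $\|uv\|_r\le c\max\{\|u\|_r,\|v\|_r\}$ for unitary $u,v$. Let $l\in\N_0$ be minimal with $2^l\ge M$. Dividing $[0,t]$ into $2^l$ equal parts, we write $\gamma_a(t)$ as a product of $2^l$ unitaries. By Gronwall's inequality, each of them has $\|\cdot\|_r$-norm at most $\exp(c)$. Multiplying neighbours in pairs $l$ times, we obtain
\[
\|\gamma_a(t)\|_r\le c^l\exp(c)\le(2+2M)^{r+2}\exp(c).
\]
Polynomial bounds for the $t$-derivatives of $\gamma_a$ follow from $\gamma_a'=\gamma_aa$.
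\end{proof}

Now let $D:=\Sigma(P)$, a closed subspace of $\Sigma(C^\infty(I,A))$.

\begin{la}\label{swindle}
There are tempered maps $\Phi\colon A\times D\to\Sigma(C^\infty(I,A))$ and $\Psi\colon D\to A\times D$ which restrict to mutually inverse bijections between $K\times D$ and $D$, with $\Psi(0)=(1,0)$.
\end{la}
\begin{proof}
Put $\pi(a):=\gamma_a(1)$. The contraction lets us change the endpoint of a path: define
\[
\nu\colon P\times A\to C^\infty(I,A),\qquad\nu(a,u):=\delta\big(\gamma_a\cdot h(\pi a)^*\cdot h(u)\big).
\]
By Lemma~\ref{odetemp}, $\pi$ and $\nu$ are tempered. For $a\in P$ and $u,v\in K$, we have $\nu(a,u)\in P$ and
\begin{equation}\label{nu}
\pi(\nu(a,u))=u,\qquad\nu(\nu(a,u),v)=\nu(a,v),\qquad\nu(a,\pi a)=a.
\end{equation}
We shift the endpoints of a sequence of paths by one place:
\begin{align*}
\Phi(u,x)&:=\big(\nu(x_1,u),\,\nu(x_2,\pi x_1),\,\nu(x_3,\pi x_2),\ldots\big),\\
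\Psi(y)&:=\big(\pi y_1,\,(\nu(y_n,\pi y_{n+1}))_{n\in\N}\big).
\end{align*}
The map $P\times P\to P$, $(a,b)\mapsto\nu(a,\pi b)$ is tempered and vanishes at $0$, and the shifts are continuous linear operators on $\Sigma(P)$. Hence $\Phi$ and $\Psi$ are tempered, by Lemma~\ref{push}.

Let $u\in K$ and $y=\Phi(u,x)$. By (\ref{nu}), $\pi y_1=u$ and $\pi y_{n+1}=\pi x_n$, whence $\nu(y_n,\pi y_{n+1})=\nu(x_n,\pi x_n)=x_n$. Thus $\Psi(y)=(u,x)$. Conversely, let $y\in D$ and $(u,x)=\Psi(y)$. Then $u=\pi y_1\in K$ and $\pi x_n=\pi y_{n+1}$. So the $n$th entry of $\Phi(u,x)$ is $\nu(x_n,\pi y_n)=\nu(y_n,\pi y_n)=y_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gamma}]
Let $\Gamma=(D,*)$ be the group for which $\Psi$ is an isomorphism onto the direct product $K\times(D,+)$. The operations of the latter are restrictions of the polynomials $(u,x)(v,x')=(uv,x+x')$ and $(u,x)\mapsto(u^*,-x)$ on $A\times D$. By Lemma~\ref{swindle}, $\Gamma$ is a tempered Lie group.

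Given $c\in C^\infty(I,D)$, define $(a(t),b(t)):=d\Psi(0,c(t))$. Then $a\in P$, because $d\pi(0,z)=\int_0^1z(s)\,ds\in\fk$ for $z\in P$. Put
\[
\Evol(c)(t):=\eta(t):=\Phi\Big(\gamma_a(t),\int_0^tb(s)\,ds\Big).
\]
The map $\Evol$ is tempered, by Lemma~\ref{odetemp} and by Lemma~\ref{push} applied to $(z,x)\mapsto\Phi(1+z,x)$. Also $\eta(0)=0$. Since $\Phi\circ\Psi=\id$, the linear map $d\Psi(\eta(t),\cdot)$ is injective. It takes the two sides of the differential equation in (\ref{ode}) to
\[
(\Psi\circ\eta)'(t)\qquad\mbox{and}\qquad{\textstyle\frac{d}{d\ve}}\big|_{\ve=0}\Psi(\eta(t))\Psi(\ve c(t)),
\]
and both equal $(\gamma_a(t)a(t),b(t))$. Hence $\Gamma$ has tempered evolution.

The formula $\zeta(t):=\Phi(\exp(ite),0)$ defines an injective smooth homomorphism $\T\to\Gamma$, with central image if $e=1$. If $A$ is nuclear, then so are $\fk$, $P\cong C^\infty(I,\R)\,\widehat\otimes\,\fk$ and $D\cong\Sigma(\R)\,\widehat\otimes\,P$, as nuclearity passes to subspaces and completed tensor products \cite[Prop.\,50.1]{Tre}. So the two choices in Proposition~\ref{examples} yield (a) and (b).

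Finally, let $\xi\colon\R\to\Gamma$ be a continuous homomorphism. The first component of $\Psi\circ\xi$ is a continuous one-parameter group in each Banach algebra $A_r$, and thus smooth. The second component is linear. Hence $\xi=\Phi\circ\Psi\circ\xi$ is smooth.
\end{proof}

\section{H\"older continuity cannot be weakened}\label{secmain}

Let $H:=\Lambda(\Gamma_1)$. By Proposition~\ref{mapgp}, this is a regular Lie group. As a manifold, it is the Fr\'echet space $\Lambda(D)\cong\Lambda(\R)\,\widehat\otimes\,D$, which is nuclear because $D$ and the power series space $\Lambda(\R)$ are. We regard $\zeta$ as a $2\pi$-periodic curve in $D$. As it is smooth and $\zeta(0)=0$, for each seminorm $q$ on $D$ there is $C_q$ such that
\begin{equation}\label{zeta}
\|\zeta(t)\|_q\le C_q\min\{|t|,1\}\le C_q|t|^{1/m}\qquad\mbox{for all $t\in\R$ and $m\in\N$.}
\end{equation}

\begin{proof}[Proof of the Main Theorem]
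The implication (a)$\Rightarrow$(b) is {\bf\ref{facts}}\,(c), and (b)$\Rightarrow$(c) is trivial. Assume that (a) fails. For each $j\in\N$, we then have $\omega(2^{-k})\ge2^{-k/j}$ for infinitely many $k$, since otherwise monotonicity would give $\omega(t)=O(t^{1/j})$. Choose $k_1<k_2<\cdots$ in $\N$ with
\begin{equation}\label{kj}
\omega(2^{-k_j})\ge2^{-k_j/j}\qquad\mbox{for all $j\in\N$,}
\end{equation}
and define
\[
\xi(t)_k:=\left\{\begin{array}{cl}\zeta(2^kt)&\mbox{if $k\in\{k_1,k_2,\ldots\}$,}\\0&\mbox{otherwise.}\end{array}\right.
\]
By (\ref{zeta}),
\begin{equation}\label{eachhold}
\|\xi(t)\|_{q,m}\le C_q|t|^{1/m}.
\end{equation}
Hence $\xi$ is a homomorphism $\T\to H$ which is continuous at the identity, and thus continuous.

For $j\ge m$, (\ref{kj}) shows that $2^{-k_j/m}\le\omega(2^{-k_j})$. So there is $c_m$ with $2^{-k_j/m}\le c_m\omega(2^{-k_j})$ for all $j$. Using (\ref{zeta}) and (\ref{subadd}), we get
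\[
\|\xi(t)\|_{q,m}\le C_qc_m\sup_j\,\omega(2^{-k_j})\min\{2^{k_j}|t|,1\}\le2C_qc_m\,\omega(|t|).
\]
Thus $\xi$ is $\omega$-continuous at the identity.

Now pick $q$ with $\|\zeta(1)\|_q>0$. Looking at the $k_j$th coordinate, we find
\[
\big\|2^{k_j}\xi(2^{-k_j})\big\|_{q,2}\ge2^{k_j/2}\|\zeta(1)\|_q\to\infty.
\]
So $\xi$ is not differentiable at $0$. Since $\xi(t)=\xi(t_0)^{-1}\xi(t_0+t)$ and left translations are smooth, $\xi$ is not differentiable at any $t_0$. Hence (c) fails.

For the final assertion, take $\omega(t):=1/\log(3+1/t)$. This function is subadditive because $\omega(t)/t$ decreases, and it violates (a).
\end{proof}

\begin{rem}
By (\ref{eachhold}), $\xi$ satisfies a H\"older condition with respect to every single seminorm. In Gl\"ockner's theorem, the exponent therefore cannot be allowed to depend on the seminorm.
\end{rem}

\begin{rem}
The set $\zeta(\T)$ is bounded in $D$ and the weights $2^{-k/m}$ tend to $0$. Hence $H$ contains $\zeta(\T)^\N\cong\T^\N$, with the product topology. In particular, every identity neighbourhood of $H$ contains non-trivial finite subgroups. This answers the question, recorded in \cite{GlS}, whether a Lie group can have small torsion subgroups.
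\end{rem}

For non-regular domains, the same threshold occurs already for real-valued homomorphisms. The law (\ref{sinh}) makes $\R$ a tempered Lie group, since all derivatives of $\sqrt{1+x^2}$ of positive order are bounded. Let $G:=\Lambda(\R,*)$ be the abelian Lie group from the Introduction.

\begin{prop}\label{character}
If $\omega$ violates condition {\rm(a)} of the Main Theorem, then there is a homomorphism $f\colon G\to\R$ which is $\omega$-continuous at the identity but not $C^1$.
\end{prop}
\begin{proof}
With $k_j$ as in (\ref{kj}), put $b_j:=k_j^{-3}\omega(2^{-k_j})$ and $f(x):=\sum_jb_j\arsinh(x_{k_j})$. The series converges because $\arsinh(x_k)=O(k)$, and $f$ is a homomorphism. If $t:=\sup_k2^{-k}|x_k|\le1$, then $|\arsinh(x_k)|\le2k\min\{2^kt,1\}$. Hence $|f(x)|\le4\,\omega(t)\sum_kk^{-2}$, by (\ref{subadd}).

Let $v_{k_j}:=1/b_j$, and $v_k:=0$ for all other $k$. Then $v\in\Lambda(\R)$, by (\ref{kj}). The terms of the series for $f(tv)/t$ are positive, and each tends to $1$ as $t\to0$. Thus $f(tv)/t\to\infty$.
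\end{proof}

\begin{rem}
The group $G$ has no exponential function. Indeed, a smooth one-parameter group with derivative $(k^2)_k$ would be $t\mapsto(\sinh(tk^2))_k$, which leaves $\Lambda(\R)$. A group with complete modelling space and without exponential function was constructed in \cite{HaS}. The present one is, in addition, abelian and modelled on a nuclear Fr\'echet space.\footnote{Thus a connected abelian Lie group with Mackey complete Lie algebra need not be regular, contrary to a remark at the end of \cite[\S2]{HaS}. The description of such groups as quotients of their Lie algebras applies to the regular ones; cf.\ \cite{GlF}.}
\end{rem}

\section{The topological group does not determine the Lie algebra}\label{seciso}

We use two standard facts. Semidirect products of regular Fr\'echet--Lie groups with respect to smooth actions are regular (see \cite[38.6]{KaM}). Simply connected regular Lie groups with isomorphic topological Lie algebras are isomorphic as Lie groups \cite[Cor.\,8.2]{Mil}.\medskip

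\begin{proof}[Proof of Theorem~A]
Let $\Gamma_2=(D,*)$ be as in Theorem~\ref{gamma}, and consider the regular Lie group $M:=\cM(\Gamma_2)$. We identify $\Gamma_2$ with the subgroup of constant functions.

The translations $(\tau_rx)(s):=x(s+r)$ are automorphisms of $M$. They satisfy $\|\tau_rx\|_{q,m}\le(1+|r|)\|x\|_{q,m}$, and Taylor's formula gives
\[
\|\tau_rx-x-rx'\|_{q,m}\le r^2(1+|r|)\|x''\|_{q,m}.
\]
Since $x\mapsto x'$ is a continuous operator on $\cM(D)$, the action $\tau\colon\R\times M\to M$ is $C^1$, with $d\tau((r,x),(r_1,x_1))=\tau_r(r_1x'+x_1)$. By induction, this formula shows that $\tau$ is smooth.

Define $\xi(t)(s):=\zeta(st)$. For $i\ge1$, the $i$th $s$-derivative is $t^i\zeta^{(i)}(st)$, and $\zeta^{(i)}$ is bounded. Together with (\ref{zeta}), this shows that $\xi(t)\in M$ and $\|\xi(t)\|_{q,m}=O(|t|^{1/m})$ as $t\to0$. Thus $\xi$ is a continuous homomorphism from $\R$ to the centre of $M$. It is not differentiable at $0$, because evaluation at $s=1/t$ gives $\|\xi(t)\|_{q,2}\ge(1+1/t)^{-1/2}\|\zeta(1)\|_q$ for $t>0$.

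Let $N:=M\times\R$. Then $\theta(x,t):=(x\,\xi(t),t)$ is an automorphism of the topological group $N$. Consider the actions of $\R$ on $N$ given by $\alpha_r(x,t):=(\tau_rx,t)$ and $\beta_r:=\theta\circ\alpha_r\circ\theta^{-1}$. Since $\tau_r\xi(t)=\xi(t)\zeta(rt)$, we have
\[
\beta_r(x,t)=\big((\tau_rx)\,\zeta(-rt),\,t\big).
\]
So both actions are smooth, although $\theta$ is not. The groups
\[
G_1:=N\rtimes_\alpha\R\qquad\mbox{and}\qquad G_2:=N\rtimes_\beta\R
\]
are regular Lie groups diffeomorphic to the Fr\'echet space $\cM(D)\times\R^2$, and $\theta\times\id\colon G_1\to G_2$ is an isomorphism of topological groups.

If $(x,t,r)$ is central in $G_1$, then $x$ is translation invariant, hence constant. So the centre of $G_1$ lies in the direct product $\Gamma_2\times\R\times\R$. By Theorem~\ref{gamma}\,(c), every continuous homomorphism $\R\to G_1$ with central image is smooth. On the other hand, $\theta\times\id$ takes the central one-parameter group $t\mapsto(1,t,0)$ of $G_1$ to $t\mapsto(\xi(t),t,0)$, which is central in $G_2$ and continuous, but not smooth. Hence $G_1$ and $G_2$ are not isomorphic as Lie groups, and therefore $L(G_1)\not\cong L(G_2)$.
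\end{proof}

\section{A dominating norm forces smoothness}\label{secpos}

To prove Theorem~B, we show that continuity implies H\"older continuity. As in the classical theory of groups without small subgroups, we measure the size of an element by the time its powers need to leave an identity neighbourhood. A related link between long products and continuity of the evolution map appears in \cite{Han}.

\begin{la}\label{escape}
Let $H$ be as in Theorem~{\rm B}. In a suitable chart around $1$, the following holds. For each seminorm $q$ on $L(H)$, there is an identity neighbourhood $V$ such that, for all real $R\ge1$,
\[
\mbox{$y^n\in V$ for all $n\in\N$ with $n\le R$}\quad\Longrightarrow\quad\|y\|_q\le(2/R)^{1/2}.
\]
\end{la}
\begin{proof}
We may enlarge $q$. We claim that then $\|y^2\|_q\ge\sqrt2\,\|y\|_q$ for $y$ near~$0$. If $H$ is locally exponential, use an exponential chart, in which $y^2=2y$. If $L(H)$ has a dominating norm $q_0$, use any chart taking $1$ to $0$, and assume $q\ge q_0$. By {\bf\ref{facts}}\,(b), there are seminorms $p$ and $r$ such that
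\[
\|y^2-2y\|_q\le\|y\|_p^2\le\|y\|_q\|y\|_r
\]
near $0$. If also $\|y\|_r\le\frac12$, then $\|y^2\|_q\ge\frac32\|y\|_q$. This proves the claim.

Let $V$ be an identity neighbourhood on which the claimed inequality holds and $q\le1$. If $y$ satisfies the hypothesis and $2^m\le R<2^{m+1}$, then $1\ge\|y^{2^m}\|_q\ge2^{m/2}\|y\|_q$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $f\colon G\to H$ be a continuous homomorphism. By {\bf\ref{facts}}\,(c), it suffices to show that $f$ is $\frac12$-H\"older at the identity. On $H$, we use the chart from Lemma~\ref{escape}. On $G$, we use a chart with derivative $\id$ at $1$ whose image is a convex $0$-neighbourhood $W\sub L(G)$. Given a seminorm $q$ on $L(H)$, let $U_q:=f^{-1}(V)$, with $V$ as in the lemma.\smallskip

{\em Step 1: $f\circ\exp$ is $\frac12$-H\"older at $0$.} Choose $p$ such that $\exp(v)\in U_q$ whenever $\|v\|_p\le1$. Then $\exp(v)^n\in U_q$ whenever $n\|v\|_p\le1$. By Lemma~\ref{escape}, $\|f(\exp v)\|_q\le(2\|v\|_p)^{1/2}$ if $\|v\|_p\le1$. (If $\|v\|_p=0$, let $R\to\infty$.) This completes the proof for locally exponential $G$. From now on, let $G$ be regular.\smallskip

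{\em Step 2: For each $q$, there are $N\in\N$ and a seminorm $p$ such that}
\begin{equation}\label{weakhold}
\|f(x)\|_q\le\sqrt2\,\|x\|_p^{1/(2N)}\qquad\mbox{whenever $\|x\|_p<1$.}
\end{equation}
Since $\evol$ is continuous, there is a seminorm $\|c\|:=\max_{i<N}\sup_t\|c^{(i)}(t)\|_{p'}$ on $C^\infty(I,L(G))$ such that $\|c\|\le1$ implies $\evol(c)\in U_q$. Fix a smooth function $b\colon I\to I$ which is $0$ near $0$ and $1$ near $1$. For $x\in W$, let $c_x$ be the left logarithmic derivative of the path $\eta_x(t):=b(t)x$ in $G$. The map $(x,t)\mapsto c_x(t)$ is smooth, so $x\mapsto c_x$ is a smooth map to $C^\infty(I,L(G))$, by the exponential law (see \cite{GaN}). As $c_0=0$, {\bf\ref{facts}}\,(a) provides $p$ such that $x\in W$ and $\|c_x\|\le\|x\|_p$ whenever $\|x\|_p<1$.

For such $x$ and $n\in\N$, consider the path which equals $x^i\,\eta_x(nt-i)$ for $t\in[\frac in,\frac{i+1}n]$ and $0\le i<n$. It is smooth and joins $1$ to $x^n$. Its logarithmic derivative is $n\,c_x(nt-i)$ on the $i$th interval, and thus has seminorm at most $n^N\|x\|_p$. Hence $x^n\in U_q$ whenever $n^N\|x\|_p\le1$, and Lemma~\ref{escape} yields (\ref{weakhold}).\smallskip

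{\em Step 3: The exponent can be made independent of $q$.} The map $\kappa(x):=\exp(-x)\,x$ is smooth near $0$, with $\kappa(0)=0$ and $d\kappa(0,\cdot)=0$. Let $\kappa^l$ denote its $l$th iterate. Since $x=\exp(x)\kappa(x)$, for each $l\in\N$ and $x$ near $0$ we have
\[
f(x)=f_l(x)\,f(\kappa^l(x)),\qquad\mbox{where}\quad f_l(x):=f(\exp x)\,f(\exp\kappa(x))\cdots f(\exp\kappa^{l-1}(x)).
\]
Each $f_l$ is $\frac12$-H\"older at $0$, by Step~1 and {\bf\ref{facts}}\,(a).

Given $q$, choose a seminorm $q'$ such that $\|yz\|_q\le\|y\|_{q'}+\|z\|_{q'}$ for $y,z\in H$ near the identity. Let $N$ and $p$ be as in Step~2 for $q'$, and choose $l$ with $2^l\ge N$. Applying {\bf\ref{facts}}\,(b) $l$ times, we find a seminorm $p_1$ such that $\|\kappa^l(x)\|_p\le\|x\|_{p_1}^N$ near $0$. Hence
\[
\|f(x)\|_q\le\|f_l(x)\|_{q'}+\sqrt2\,\|x\|_{p_1}^{1/2}
\]
near $0$. Thus $f$ is $\frac12$-H\"older at the identity.
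\end{proof}

\begin{rem}
The group $H$ of the Main Theorem only narrowly escapes Theorem~B. The topology of $L(H)$ is given by the norms
\[
p_m(x):=\sup_{k,n}\,2^{-k/m}n^m\|x_{k,n}\|_{C^m(I,A_m)}.
\]
Let $p_0(x):=\sup_{k,n}2^{-k}\|x_{k,n}\|_{C(I,B)}$. The Landau--Kolmogorov inequality and the estimate $\|z\|_m^2\le\|z\|\,\|z\|_{2m}$ on $A$ give $\|a\|_{C^m(I,A_m)}\le C_m\|a\|_{C(I,B)}^{1/4}\|a\|_{C^{2m}(I,A_{2m})}^{3/4}$. Comparing weights, we obtain
\[
p_m\le C_m\,p_0^{\vartheta}\,p_{2m}^{1-\vartheta}\qquad\mbox{with $\vartheta=\frac1{4m}$.}
\]
So Theorem~B becomes false if the exponent $\frac12$ in the condition $p\le q_0^{1/2}r^{1/2}$ is allowed to depend on $p$.
\end{rem}

\appendix
\section{Proofs of the results on tempered maps}\label{appa}

\begin{proof}[Proof of Lemma~\ref{push}]
Let $q$ be a seminorm on $F$. The maps $d\phi(x,v)$ and $d^2\phi(x,v,v)$ are polynomially bounded, and homogeneous in $v$ of degree $1$ and $2$, respectively. Rescaling $v$ and using Taylor's formula with integral remainder, we find $p$, $C$ and $N$ such that
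\begin{align}
\|\phi(x+v)-\phi(x)\|_q&\le C\,\|v\|_p\,(1+\|x\|_p+\|v\|_p)^N,\label{t1}\\
\|\phi(x+v)-\phi(x)-d\phi(x,v)\|_q&\le C\,\|v\|_p^2\,(1+\|x\|_p+\|v\|_p)^N\label{t2}
\end{align}
for all $x,v\in E$. The right hand sides are sums of monomials in $\|x\|_p$ and $\|v\|_p$, with positive coefficients and degrees between $1$ and $N+2$.

Let $X=\N$ and $x,v\in\cF(E)$. Evaluate at $s\in X$, multiply by $w_m(s)$, and use (\ref{weights}). This shows that (\ref{t1}) and (\ref{t2}) remain valid for $\phi_*$ and $(d\phi)_*$, with the seminorms $\|\cdot\|_{q,m}$ on the left and $\|\cdot\|_{p,m(N+2)}$ on the right.

If $X=I$ or $X=\R$, let $\phi_m\colon E^{m+1}\to F^{m+1}$ be the map which expresses the derivatives of order $\le m$ of a curve $\phi\circ x$ through those of $x$. By the Chain Rule, $\phi_m$ is tempered and $\phi_m(0)=0$. By Schwarz' theorem, $d(\phi_m)=(d\phi)_m$. Applying the preceding argument to $\phi_m$, we get the same estimates for $\phi_*$, with $p$, $C$ and $N$ now depending on $m$.

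Taking $x=0$ in the first estimate shows that $\phi_*$ maps $\cF(E)$ to $\cF(F)$ and is polynomially bounded. The same estimate shows that $\phi_*$ is continuous. These conclusions also apply to $d\phi$. By the second estimate, $\phi_*$ has the directional derivatives $(d\phi)_*$. Hence $\phi_*$ is $C^1$, with $T(\phi_*)=(T\phi)_*$. As $T\phi$ is tempered and vanishes at $0$, the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mapgp}]
Let $\cF\in\{\Lambda,\cM\}$. The group operations of $\cF(\Gamma)$ are smooth by Lemma~\ref{push}. Interchanging the variables identifies the Fr\'echet spaces $C^\infty(I,\cF(D))$ and $\cF(C^\infty(I,D))$. Indeed, by Taylor's formula in $t$, both consist of the smooth functions $x\colon I\times X\to D$ for which all seminorms $\sup_{t,s}w_m(s)\|\partial_t^j\partial_s^ix(t,s)\|_q$ are finite (with $i=0$ if $X=\N$), and these seminorms define both topologies.

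Since $\Evol(0)=0$, Lemma~\ref{push} shows that $\Evol_*$ is a smooth self-map of $C^\infty(I,\cF(D))$. The curve $\Evol_*(c)$ solves (\ref{ode}) in $\cF(\Gamma)$, because this can be tested with the point evaluations, which are continuous linear maps and group homomorphisms. Hence $\cF(\Gamma)$ is regular.
\end{proof}

\section{Two unitary groups with polynomial contractions}\label{appb}

We prove Proposition~\ref{examples}, using the notation of {\bf\ref{alg}}. Note that
\begin{equation}\label{bern}
\|y\|_r\le n^r\|y\|\qquad\mbox{for all $n\in\N$ and $y\in V_n$.}
\end{equation}
Call a uniformly bounded family $(\beta_t)_{t\in\R}$ of real multilinear maps $B^d\to B$ {\em controlled\/} if there is a polynomial $m\colon\N\to\N$ with the following property: for all $x_1,\ldots,x_d\in V_n$, the function $t\mapsto\beta_t(x_1,\ldots,x_d)$ is a trigonometric polynomial of degree $\le m(n)$ with coefficients in $V_{m(n)}$.

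\begin{la}\label{control}
A controlled family defines a continuous multilinear map $A^d\to C^\infty(\T,A)$.
\end{la}
\begin{proof}
For $x_1,\ldots,x_d\in V_n$, the Fourier coefficients of $\beta_t(x_1,\ldots,x_d)$ have norm at most $C\prod_i\|x_i\|$. By (\ref{bern}),
\[
\|\partial_t^j\beta_t(x_1,\ldots,x_d)\|_r\le C\,(2m(n)+1)\,m(n)^{j+r}\prod_i\|x_i\|.
\]
Taking differences of successive best approximations, we write each $x\in A$ as $\sum_{n\ge1}x^{[n]}$, where $x^{[n]}\in V_n$ and $\|x^{[n]}\|\le2n^{-r'}\|x\|_{r'}$ for all $r'$. Expand all $d$ arguments in this way, and apply the displayed estimate with $n=n_1\cdots n_d$. For $r'$ large in terms of $j$ and $r$, the resulting series converges absolutely in $C^j(\T,A_r)$, and its sum has norm at most $C'\prod_i\|x_i\|_{r'}$.
\end{proof}

Consider the maps $K\to K$ which are restrictions of continuous polynomials on $A$. They form a group under pointwise multiplication. Write $f\simeq g$ if there is a continuous polynomial $h\colon A\to C^\infty(I,A)$ such that $t\mapsto h_t(u):=h(u)(t)$ is a path in $K$ from $f(u)$ to $g(u)$, for each $u\in K$. This is an equivalence relation: two consecutive homotopies $h$ and $\widetilde h$ combine to $h_t(u)\,h_1(u)^*\,\widetilde h_t(u)$. It is compatible with pointwise products, so we may cancel factors. We have to show that $1\simeq\id$. The homotopies below are adapted from \cite{Cu3} and \cite{Cu2}. Their parameter intervals are tacitly rescaled to $I$.

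\begin{center}{\bf The first example}\end{center}

Let $(\ve_n)_{n\ge0}$ be the standard basis of $\ell^2$, $S\ve_n:=\ve_{n+1}$, and $\cT:=C^*(S)$ be the Toeplitz algebra. It contains the algebra $\cK$ of compact operators, with matrix units $e_{ij}=S^i(1-SS^*)S^{*j}$. By Coburn's theorem \cite{Cob}, every isometry in a unital $C^*$-algebra is the image of $S$ under a unique unital $*$-homomorphism. Let $\cT_0$ be the kernel of the character $S\mapsto1$. Put
\[
B:=\C1+\cT\otimes\cK,\qquad J:=\cT_0\otimes\cK,\qquad e:=e_{00}\otimes e_{00}.
\]
For $n\ge1$, let $V_n$ be spanned by $1$ and the $S^aS^{*b}\otimes e_{ij}$ with $a,b,i,j\le n$. The conditions of {\bf\ref{alg}} hold, $e\in V_1\cap J$, and $\dim V_n=O(n^4)$.\smallskip

{\em Nuclearity.} By Auerbach's lemma, there are linear projections $\Pi_n$ of $B$ onto $V_n$ with $\|\Pi_n\|\le\dim V_n$. The operator $\Pi_n-\Pi_{n-1}$ vanishes on $V_{n-1}$ and has range in $V_n$. By (\ref{bern}), its norm as a map $A_{r+10}\to A_r$ is $O(n^{-6})$, and so its nuclear norm is $O(n^{-2})$. These operators sum to the inclusion $A_{r+10}\to A_r$, since $\|x-\Pi_nx\|\le(1+\|\Pi_n\|)\rho_n(x)\to0$. So the inclusions are nuclear, and $A$ is a nuclear space.\smallskip

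{\em Contracting a corner.} In $\cT\otimes\cT$, consider the isometries
\begin{align*}
v_t&:=S^2S^*\otimes1+\cos t\;e_{00}\otimes S+\sin t\;e_{10}\otimes1,\\
\widetilde v_t&:=S^2S^*\otimes1+\cos t\;e_{00}\otimes1+\sin t\;e_{10}\otimes1.
\end{align*}
They determine homomorphisms $\cT\to\cT\otimes\cT$. Tensoring with $\id_\cK$ and adjoining units, we obtain unital $*$-homomorphisms $\phi_t,\psi_t\colon B\to\C1+\cT\otimes\cT\otimes\cK$. Since $v_t-\widetilde v_t$ lies in the ideal $\cK\otimes\cT_0$, the difference $\phi_t-\psi_t$ takes values in $\cK\otimes J$. Clearly $\phi_{\pi/2}=\psi_{\pi/2}$. The operators $v_0$ and $\widetilde v_0$ leave $\ve_0\otimes\ell^2$ and its orthogonal complement invariant. They act as $S$ and $1$ on the former, and agree on the latter. Hence
\[
\phi_0(u)\psi_0(u)^*=1+e_{00}\otimes(u-1)\qquad\mbox{for all $u\in K$.}
\]
The bijection $\langle k,i\rangle:=\frac12(k+i)(k+i+1)+i$ from $\N_0^2$ to $\N_0$ gives an isomorphism
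\[
\iota\colon\cK\otimes\cT\otimes\cK\to\cT\otimes\cK,\qquad e_{kl}\otimes y\otimes e_{ij}\mapsto y\otimes e_{\langle k,i\rangle,\langle l,j\rangle},
\]
which takes $\cK\otimes J$ onto $J$. Define $\beta_t(x,y):=\iota\big((\phi_t(x)-\psi_t(x))\,\psi_t(y)^*\big)$.

This family is controlled. To see this, let $x,y$ be spanning elements of $V_n$, and expand the argument of $\iota$ into products of at most $4n$ summands of $v_t$, $\widetilde v_t$ and their adjoints. The products involving only $S^2S^*\otimes1$ and its adjoint cancel. Every other non-zero term is a trigonometric polynomial of degree $\le4n$ times some $e_{kl}\otimes S^aS^{*b}\otimes e_{ij}$ with all indices $\le4n$. So a quadratic polynomial $m$ will do.

For $u\in K$, the element $1+\beta_t(u,u)$ is the image of the unitary $\phi_t(u)\psi_t(u)^*\in1+\cK\otimes J$ under the unital extension of $\iota$. By Lemma~\ref{control}, it lies in $K$, and we obtain $1\simeq\sigma$, where
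\[
\sigma(u):=1+(1\otimes W)(u-1)(1\otimes W)^*,\qquad W\ve_i:=\ve_{g(i)},\quad g(i):=\langle0,i\rangle.
\]

{\em Moving into the corner.} The function $g$ is strictly increasing, $g(0)=0$, and $g(i)>i$ for $i\ge1$. For $i\ge1$, let $R_i(t)$ be the rotation through the angle $t$ in the plane of $\ve_i$ and $\ve_{g(i)}$, with $R_i(\frac\pi2)\ve_i=\ve_{g(i)}$. Since $R_i(t)$ fixes $\ve_n$ for $i>n$, the formula
\[
W_t\ve_n:=R_1(t)\cdots R_n(t)\ve_n
\]
defines an isometry $W_t$ of $\ell^2$. We have $W_0=1$. Also $W_{\pi/2}=W$, because $R_i(t)$ fixes $\ve_{g(n)}$ for $i<n$. Moreover, $W_t\ve_n$ is a trigonometric polynomial of degree $\le n$ with values in the span of $\ve_0,\ldots,\ve_{g(n)}$. Hence the unital $*$-endomorphisms
\[
z1+x\;\mapsto\;z1+(1\otimes W_t)\,x\,(1\otimes W_t)^*\qquad(z\in\C,\ x\in\cT\otimes\cK)
\]
of $B$ form a controlled family. They preserve $J$. Thus $\id\simeq\sigma\simeq1$.

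\begin{center}{\bf The second example}\end{center}

Let $B:=J:={\mathcal O}_2$ be the universal $C^*$-algebra generated by isometries $S_1,S_2$ with $S_1S_1^*+S_2S_2^*=1$ \cite{Cu1}, and $e:=1$. For $n\ge1$, let $V_n$ be spanned by the words of length $\le n$ in the $S_i$ and $S_i^*$.

For an isometry $v\in A$, the formula $\sigma_v(u):=1+v(u-1)v^*$ defines an endomorphism of the group $K$, and $\sigma_v\circ\sigma_w=\sigma_{vw}$. If $v^*w=0$, then $v\cos t+w\sin t$ is a path of isometries, whence $\sigma_v\simeq\sigma_w$. With $\sigma:=\sigma_{S_2}$, we therefore have
\begin{equation}\label{corners}
\sigma_{S_1}\simeq\sigma,\qquad\sigma_{S_1S_1}\simeq\sigma,\qquad\sigma_{S_1S_2}\simeq\sigma.
\end{equation}
The element $z:=\sum_{i,j}S_iS_jS_i^*S_j^*$ is a self-adjoint unitary, so $z_t:=\frac12(1+z)+\frac12\exp(it)(1-z)$ is unitary for all $t$. Let $\lambda_t$ be the unital $*$-endomorphism of $B$ with $\lambda_t(S_j)=z_tS_j$. This family is controlled, with $m(n)=5n$. We have $\lambda_0=\id$. Since $zS_j=\sum_iS_iS_jS_i^*$, we also have $\lambda_\pi(x)=S_1xS_1^*+S_2xS_2^*$ for all $x\in B$. By Lemma~\ref{control},
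\begin{equation}\label{double}
\id\simeq\lambda_\pi|_K=\sigma_{S_1}\cdot\sigma_{S_2}.
\end{equation}
Composing with $\sigma_{S_1}$ gives $\sigma_{S_1}\simeq\sigma_{S_1S_1}\cdot\sigma_{S_1S_2}$. By (\ref{corners}), this means $\sigma\simeq\sigma\cdot\sigma$, and so $\sigma\simeq1$. Now (\ref{corners}) and (\ref{double}) yield $\id\simeq\sigma\cdot\sigma\simeq1$. This completes the proof of Proposition~\ref{examples}.\hspace*{\fill}$\Box$

\end{document}
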